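\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ve}{\varepsilon}
\newcommand{\heading}[1]{\bigskip\begin{center}\textbf{#1}\end{center}\medskip}

\begin{document}

\begin{center}
\begin{large}
\textbf{The Local Isometric Embedding in $\R^{6}$ of
Three-Dimensional Riemannian Manifolds With Curvature Changing Sign
to Arbitrary Order}
\end{large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
Three is the last dimension in which the smooth local isometric
embedding problem of Schl\"afli is undecided. The known results
require that the curvature tensor, or its first derivative, be
nonzero at the point in question. We prove a $C^{\infty}$ local
embedding theorem in $\R^{6}$ under a monotonicity condition on the
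curvature which allows arbitrarily high, and even infinite, order of
vanishing. As a corollary we settle the case of curvature changing
sign to any finite order across a smooth surface. We also obtain
embeddings for an open set of curvature jets in every odd order.
\end{abstract}

\heading{0. Introduction}

Let $(M^{3},g)$ be a smooth Riemannian manifold and let $p\in M$. A
problem going back to Schl\"afli asks whether some neighborhood of
$p$ is isometric to a smooth submanifold of $\R^{6}$. In dimension
$n$ the corresponding target is $\R^{n(n+1)/2}$, and for analytic
metrics the embedding exists by the theorem of Janet [7] and Cartan
[2]. For smooth metrics, recent preprints give a counterexample when
$n=2$ [12], and treat $n=4$ [10] and $n\geq5$ [14] affirmatively.
The case $n=3$ remains.

Let $\Rm$ be the curvature tensor, normalized so that $\Rm(V,W,V,W)$
is the sectional curvature when $V,W$ are orthonormal. Bryant,
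Griffiths, and Yang [1] obtained an embedding in $\R^{6}$ when the
Einstein tensor at $p$ has rank at least two. Nakamura and Maeda
[11], and Goodman and Yang [4], weakened this to $\Rm(p)\neq0$;
another proof was given by Chen, Clelland, Slemrod, Wang, and Yang
[3]. Poole [13] treated the case $\Rm(p)=0$, $\nabla\Rm(p)\neq0$. We
know of no general result which allows both $\Rm$ and $\nabla\Rm$ to
vanish at $p$. For surfaces, a change of sign of higher order was
handled by Khuri [8] and by Han [5]. Our first result is the
three-dimensional counterpart of their work.\medskip

\textbf{Theorem 0.1.} \textit{Let $\{H=0\}$, $dH\neq0$, be a smooth
surface through $p$. Suppose that $\Rm=H^{m}R_{0}$ near $p$, where
$m$ is odd and $R_{0}$ is a smooth tensor with $R_{0}(p)\neq0$. Then
a neighborhood of $p$ admits a $C^{\infty}$ isometric embedding into
$\R^{6}$.}\medskip

The next theorem makes no assumption on the zero set of the
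curvature. Its hypothesis is an open condition on the leading Taylor
coefficient. For $m=1$ it is Poole's theorem.\medskip

\textbf{Theorem 0.2.} \textit{Let $m$ be odd, and suppose that in
normal coordinates at $p$ we have $\Rm=R^{(m)}(x)+O(|x|^{m+1})$, with
$R^{(m)}$ homogeneous of degree $m$. If there are vectors $V,W$ such
that $(\partial_{V}R^{(m)})(V,W,V,W)>0$ for all $x\neq0$, then a
neighborhood of $p$ admits a $C^{\infty}$ isometric embedding into
$\R^{6}$.}\medskip

Both theorems are special cases of the following one, which also
applies to metrics whose curvature vanishes to infinite order at
$p$. Let $d$ denote the distance to $p$.\medskip

\textbf{Theorem 0.3.} \textit{Suppose that there are smooth vector
fields $V,W$ near $p$, and a constant $C>0$, such that}
\begin{equation}\label{mono}
d^{-1}|\Rm|+|\nabla\Rm|\leq C\,(\nabla_{V}\Rm)(V,W,V,W)
\end{equation}
\textit{in a punctured neighborhood of $p$. Then a neighborhood of
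$p$ admits a $C^{\infty}$ isometric embedding into $\R^{6}$.}\medskip

\textbf{Remark.} \textit{These theorems do not decide Schl\"afli's
problem for all smooth metrics in dimension three. In particular,
zeros of even order do not satisfy} (\ref{mono}).\medskip

The difficulty is as follows. The linearized equations reduce to a
first order $3\times3$ system [1]. At a zero of the curvature, for
the embeddings considered here, its characteristic cubic degenerates
to a triangle. Near each of the three vertices the system behaves
like a second order equation of mixed type.

We deal with this by means of the main idea of [8]. The coefficients
of the linearization degenerate in the manner needed for an energy
estimate, but only up to terms controlled by the error in the
nonlinear equation. One therefore solves a perturbed linear equation,
with a perturbation that shrinks as the iteration proceeds. In our
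setting the required degeneracy comes from the Gauss and Codazzi
equations, and the perturbation is a penalty term tied to the current
error. The energy estimate is of Carleman type, and is computed as in
[6, Chapter VIII]. The use of a weight which depends on the desired
Sobolev index comes from Kohn [9].

We now set up the equation. Throughout, $(a,b,c)$ denotes a
permutation of $(1,2,3)$. If $V(p)$ and $W(p)$ are dependent, then
(\ref{mono}) forces $g$ to be flat near $p$, so we assume that they
are independent. Replacing $V,W$ by fields which are constant in
normal coordinates changes the right-hand side of (\ref{mono}) by
$O(d)|\nabla\Rm|$, and hence only changes $C$. Complete $V,W$ to a
basis $V,W,Z$, and put
\[
e_{a}=V+t_{a}W+t_{a}^{2}Z,\qquad (t_{1},t_{2},t_{3})=(-t,0,t),\qquad
(\ell_{1},\ell_{2},\ell_{3})=(1,-2,1).
\]
Then $e_{a}\wedge e_{b}=(t_{b}-t_{a})V\wedge W+O(t^{2})$, and
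$-(\ell_{b}+\ell_{c})(t_{b}-t_{a})(t_{c}-t_{a})=2t^{2}$ for each $a$.
By (\ref{mono}) it follows that
\[
-\big((\ell_{b}\nabla_{e_{c}}+\ell_{c}\nabla_{e_{b}})\Rm\big)
(e_{a},e_{b},e_{a},e_{c})=(2+O(t))\kappa,
\]
where $\kappa=t^{2}(\nabla_{V}\Rm)(V,W,V,W)\geq0$. Fix $t>0$ small,
and use the normal coordinates $x$ with $\partial_{a}=e_{a}$ at $p$.
These need not be orthonormal. Since the Christoffel symbols are
$O(|x|)$, near the origin we have
\begin{equation}\label{coord}
|R_{ijkl}|\leq C_{0}|x|\kappa,\qquad|\partial R_{ijkl}|\leq
C_{0}\kappa,\qquad
-(\ell_{b}\partial_{c}+\ell_{c}\partial_{b})R_{abac}\geq\kappa.
\end{equation}

Let $B_{r}=\{|x|<r\}$ and $g_{0}=g(0)$. For small $\ve>0$ let
$g_{\ve}=g_{ij}(\ve x)dx^{i}dx^{j}$ on $B_{3}$. As $\Rm(p)=0$, we
have $g_{\ve}-g_{0}=O(\ve^{3})$ in every $C^{j}$ norm. Identify
$\R^{6}$ with $(\R^{3},g_{0})\oplus\R^{3}$, and look for an isometric
immersion of $g_{\ve}$ in the form
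\[
u=(x+\ve^{2}w',\,\ve w''),\qquad w=(w',w'').
\]
(A scaling of this kind is also used in [10].) The metric induced by
$u$ is $g_{\ve}+\ve^{2}\Phi(w)$, where
\begin{equation}\label{Phi}
\begin{split}
\Phi(w)_{ij}={}&g_{0}(\partial_{i},\partial_{j}w')
+g_{0}(\partial_{j},\partial_{i}w')
+\partial_{i}w''\cdot\partial_{j}w''\\
&+\ve^{2}g_{0}(\partial_{i}w',\partial_{j}w')
-\ve^{-2}(g_{\ve}-g_{0})_{ij}.
\end{split}
\end{equation}
If $\Phi(w)=0$ in $B_{1}$, then $\ve u(x/\ve)$ is an isometric
immersion of $g$, and so an embedding near $p$. Define $w_{0}$ by
$(w_{0}'')_{a}=x_{a}^{2}/2$ and
$g_{0}(\partial_{a},w_{0}')=-x_{a}^{3}/6$. Then
\begin{equation}\label{start}
\Phi(w_{0})=O(\ve)\quad\text{in every }C^{j}(B_{3})\text{ norm}.
\end{equation}

In \S1 we put the linearization of (\ref{Phi}) into a canonical form.
The basic estimate for this form is proved in \S2. In \S3 it is used
to solve the perturbed linear equation, with bounds for higher
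derivatives. The iteration is carried out in \S4, and completes the
proof of Theorem 0.3. The appendix, \S5, deduces Theorems 0.1 and 0.2
and gives examples.

\heading{1. Reduction to Canonical Form}

Let $\eta$ be small, let $0<\ve\leq\eta$, and let $w$ be smooth with
$|w-w_{0}|_{C^{20}(B_{3})}\leq\eta$. In Lemmas 1.1--1.3 all constants
depend only on $g$. By a \textit{function of the $j$-jet} we mean a
smooth function of the $j$-jet of $w$ and of $\ve$, up to and
including $\ve=0$. We write
\[
\omega(x)=\ve\kappa(\ve x),\qquad
|\Phi|_{3}(x)=\sum_{|\beta|\leq3}|\partial^{\beta}\Phi(w)(x)|,
\]
and we take $\sup|\Phi|_{3}$ as the $C^{3}$ norm of $\Phi(w)$.

From now on $\nabla$ is the connection of the induced metric
$\widehat{g}=g_{\ve}+\ve^{2}\Phi(w)$. For $\alpha=1,2,3$ let
$h^{\alpha}=\nabla^{2}w''_{\alpha}$, and let
$N_{\alpha}=(\ve n_{\alpha},\mathbf{e}_{\alpha})$ be the normal
vector to $u$ whose last three components form the $\alpha$-th
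standard basis vector. The $n_{\alpha}$ are functions of the $1$-jet.
The second fundamental form $\nabla^{2}u$ is normal, and its last
three components are $\ve h^{\alpha}$. Therefore
\begin{equation}\label{II}
\nabla^{2}u=\ve\sum_{\alpha}h^{\alpha}N_{\alpha}.
\end{equation}
Note that $h^{\alpha}-dx_{\alpha}^{2}$ and
$N_{\alpha}\cdot N_{\beta}-\delta_{\alpha\beta}$ are $O(\eta)$ in
$C^{1}$. We first choose a frame adapted to the $h^{\alpha}$; compare
the normal forms in [1].\medskip

\textbf{Lemma 1.1.} \textit{There are functions $E_{ab}$ and $k_{a}$
of the $2$-jet, which are $O(\eta)$ in $C^{1}$, with the following
property. If $X_{a}=\partial_{a}+E_{ab}\partial_{b}
+E_{ac}\partial_{c}$ and}
\[
\pi_{a}F=F(X_{b},X_{c})+\tfrac{1}{2}k_{a}F(X_{a},X_{a})
\]
\textit{for symmetric tensors $F$, then $\pi_{a}h^{\alpha}=0$ for all
$a$ and $\alpha$.}\medskip

\textit{Proof.} There are nine equations for nine unknowns. When
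$h^{\alpha}=dx_{\alpha}^{2}$ they are solved by $E=k=0$. At this
solution the linear parts of $\pi_{a}h^{a}$, $\pi_{a}h^{b}$,
$\pi_{a}h^{c}$ are $k_{a}/2$, $E_{cb}$, $E_{bc}$. The implicit
function theorem now applies. q.e.d.\medskip

Write $\nabla_{X_{j}}X_{l}=\sum_{d}\gamma_{jl}^{d}X_{d}$ and
$[X_{j},X_{l}]=\sum_{d}c_{jl}^{d}X_{d}$. For $v=(v_{1},v_{2},v_{3})$
define
\begin{equation}\label{L}
(Lv)_{a}=X_{b}v_{c}+X_{c}v_{b}+k_{a}X_{a}v_{a}
+\sum_{d}\Gamma_{ad}v_{d},
\end{equation}
where $\Gamma_{ad}=-\gamma_{bc}^{d}-\gamma_{cb}^{d}
-k_{a}\gamma_{aa}^{d}$.\medskip

\textbf{Lemma 1.2.} \textit{Given $v$ and a symmetric tensor $F$,
there is a variation $\dot{w}$ such that $G=\Phi'(w)\dot{w}-F$
satisfies}
\[
G(X_{a},X_{a})=0,\qquad G(X_{b},X_{c})=(Lv)_{a}-\pi_{a}F.
\]
\textit{It is a linear combination of $v$, $\partial v$, and $F$,
whose coefficients are functions of the $3$-jet.}\medskip

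\textit{Proof.} Let $\dot{u}=(\ve^{2}\dot{w}',\ve\dot{w}'')$, and put
\begin{align*}
\vartheta_{j}&=\ve^{-2}\partial_{j}u\cdot\dot{u}
=g_{0}(\partial_{j}+\ve^{2}\partial_{j}w',\dot{w}')
+\partial_{j}w''\cdot\dot{w}'',\\
\varphi_{\alpha}&=\ve^{-1}N_{\alpha}\cdot\dot{u}
=\dot{w}''_{\alpha}+\ve^{2}g_{0}(n_{\alpha},\dot{w}').
\end{align*}
The map $\dot{w}\mapsto(\vartheta,\varphi)$ is pointwise invertible,
also for $\ve=0$. By (\ref{II}),
\[
(\Phi'(w)\dot{w})_{ij}=\nabla_{i}\vartheta_{j}
+\nabla_{j}\vartheta_{i}-2\sum_{\alpha}\varphi_{\alpha}h^{\alpha}_{ij}.
\]
Define the one-form $\vartheta$ by $\vartheta(X_{a})=v_{a}$. The
matrix $h^{\alpha}(X_{a},X_{a})$ is close to the identity, so
$\varphi$ can be chosen to make $G(X_{a},X_{a})=0$ for all $a$. Then
$G(X_{b},X_{c})=\pi_{a}G$, and this equals $(Lv)_{a}-\pi_{a}F$ by
Lemma 1.1. q.e.d.\medskip

For a small constant $\mu>0$ let
\[
\psi=x_{1}-2x_{2}+x_{3}+\tfrac{\mu}{2}|x|^{2},\qquad
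\psi_{a}=X_{a}\psi.
\]
The next lemma shows how the coefficients of $L$ degenerate, modulo
the error $\Phi(w)$.\medskip

\textbf{Lemma 1.3.} \textit{If $\mu$ and $\eta$ are sufficiently
small, then in $B_{2}$}
\begin{align*}
|k|+|\partial k|+|c_{bc}^{a}|+|\Gamma_{aa}|
&\leq C(\omega+|\Phi|_{3}),\\
(\psi_{b}X_{c}+\psi_{c}X_{b})k_{a}&\geq\omega-C|\Phi|_{3}.
\end{align*}

\textit{Proof.} Let $\widehat{R}$ be $\ve^{-2}$ times the curvature
tensor of $\widehat{g}$. The corresponding tensor for $g_{\ve}$ has
components $R_{ijkl}(\ve x)$. Hence
$\widehat{R}_{ijkl}-R_{ijkl}(\ve x)$ and its first derivatives are
$O(|\Phi|_{3})$. By (\ref{coord}),
\begin{equation}\label{Rhat}
\begin{gathered}
|\widehat{R}|+|\partial\widehat{R}|\leq C(\omega+|\Phi|_{3}),\\
-(\ell_{b}\partial_{c}+\ell_{c}\partial_{b})\widehat{R}_{abac}
\geq\omega-C|\Phi|_{3}.
\end{gathered}
\end{equation}

Put $Y_{a}=\ve^{-1}\nabla^{2}u(X_{a},X_{a})$. Then
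$\ve^{-1}\nabla^{2}u(X_{b},X_{c})=-\frac{1}{2}k_{a}Y_{a}$ by Lemma
1.1, and $Y_{j}\cdot Y_{l}-\delta_{jl}=O(\eta)$ in $C^{1}$. The Gauss
equation gives
\[
\varrho_{a}:=\widehat{R}(X_{a},X_{b},X_{a},X_{c})
=-\tfrac{1}{2}|Y_{a}|^{2}k_{a}
-\tfrac{1}{4}(Y_{b}\cdot Y_{c})k_{b}k_{c}.
\]
Regard the last term as linear in $k_{c}$, with a small coefficient.
We find $k=-2(I+E')\varrho$, where the matrix $E'$ is $O(\eta)$ in
$C^{1}$. With (\ref{Rhat}) this gives the bound for
$|k|+|\partial k|$. It also gives
\[
(\psi_{b}X_{c}+\psi_{c}X_{b})k_{a}\geq
2\omega-C(\mu+\eta)\omega-C|\Phi|_{3},
\]
which implies the second assertion.

Since $h^{\alpha}$ is a Hessian, the Ricci identity shows that
\[
(\nabla_{X_{b}}h^{\alpha})(X_{c},X_{a})
-(\nabla_{X_{c}}h^{\alpha})(X_{b},X_{a})=O(|\widehat{R}|).
\]
The off-diagonal components $h^{\alpha}(X_{j},X_{l})$, and their
first derivatives, are $O(|k|+|\partial k|)$. So, with
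$h^{\alpha}_{d}=h^{\alpha}(X_{d},X_{d})$, we obtain
\[
(\gamma_{cb}^{a}-\gamma_{bc}^{a})h^{\alpha}_{a}
+\gamma_{ca}^{b}h^{\alpha}_{b}-\gamma_{ba}^{c}h^{\alpha}_{c}
=O(|k|+|\partial k|+|\widehat{R}|).
\]
The matrix $(h^{\alpha}_{d})$ is close to the identity. Thus every
connection coefficient with three distinct indices is
$O(\omega+|\Phi|_{3})$. The bounds for $c_{bc}^{a}$ and $\Gamma_{aa}$
follow. q.e.d.\medskip

We now fix $\mu\leq1/8$, and transfer $L$ to the torus
$\T=(\R/8\mathbb{Z})^{3}$. Let $\chi_{0}\in C_{c}^{\infty}(B_{3})$
equal $1$ on $B_{2}$, and multiply $X_{a}-\partial_{a}$, $k_{a}$, and
$\Gamma_{ad}$ by $\chi_{0}$. Extend $\psi$ from $B_{2}$ to a fixed
smooth function on $\T$, and set $\omega=0$ outside $B_{2}$. The
function $\omega$ will never be differentiated.

The linear theory uses only the following hypotheses. They involve a
parameter $\Lambda\geq1$, a smooth function $\zeta$ with
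$0<\zeta\leq1$, and constants $C_{1}$ and $A_{j}$ which do not depend
on $\eta$.\medskip

\noindent(H1) The coefficients of $X_{a}$, and the functions $k_{a}$,
$\Gamma_{ad}$, have $C^{j}$ norm at most $A_{j}\Lambda^{(j-17)_{+}}$
for all $j$. Also
$|X_{a}-\partial_{a}|_{C^{1}}+|k|+\omega\leq C_{1}\eta$.\smallskip

\noindent(H2) $\zeta=1$ outside $B_{2}$, and
$|\partial^{\gamma}\zeta|\leq A_{|\gamma|}\Lambda^{|\gamma|/2}\zeta$
for all $\gamma$.\smallskip

\noindent(H3) $|k|+|\partial k|+|c_{bc}^{a}|+|\Gamma_{aa}|\leq
C_{1}\widehat{\omega}$ on $\T$, where
$\widehat{\omega}=\omega+\zeta^{2}$.\smallskip

\noindent(H4) $(\psi_{b}X_{c}+\psi_{c}X_{b})k_{a}\geq
\omega-C_{1}\zeta^{2}$ in $B_{2}$.\medskip

\noindent By Lemma 1.3, (H3) and (H4) hold when $\zeta=1$ outside
$B_{2}$ and $|\Phi|_{3}\leq C\zeta^{2}$ in $B_{2}$. Until the end of
\S3, constants may depend on $C_{1}$, $\mu$, and the $A_{j}$, but not
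otherwise on $L$, $\zeta$, or $\Lambda$.

Call a function \textit{controlled} if its $C^{j}$ norm is at most
$C_{j}\Lambda^{(j-10)_{+}}$ for every $j$. Call a second order
operator with controlled scalar or matrix coefficients
\textit{admissible} if, when its principal part is written in terms
of the $X_{j}X_{l}$, the coefficient of each $X_{a}^{2}$ is
$O(\widehat{\omega})$. We write $\equiv$ for equality modulo
admissible operators. Adjoints of admissible operators are
admissible. By (H3), $X_{a}X_{b}X_{c}\equiv X_{1}X_{2}X_{3}$, and a
second order operator is admissible if its leading coefficients are
$O(|k|+|\partial k|)$. The canonical form is based on the scalar
operator
\[
P=(2+k_{1}k_{2}k_{3})X_{1}X_{2}X_{3}-\sum_{a}k_{a}X_{a}^{3}.
\]

\textbf{Lemma 1.4.} \textit{There is a second order $3\times3$
operator $Q$, with controlled coefficients, such that
$\mathcal{P}:=LQ\equiv P\,I$.}\medskip

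\textit{Proof.} We construct the third column of $Q$; the other two
are obtained by permuting the indices. For a scalar function $z$ let
\begin{align*}
v_{1}&=(X_{1}X_{3}-k_{2}X_{2}^{2}+\alpha_{1}X_{3})z,\\
v_{2}&=(X_{2}X_{3}-k_{1}X_{1}^{2}+\alpha_{2}X_{3})z,\\
v_{3}&=(k_{1}k_{2}X_{1}X_{2}-X_{3}^{2})z.
\end{align*}
The leading terms form a column of the cofactor matrix of the symbol
of $L$. So the third order terms cancel in $(Lv)_{1}$ and $(Lv)_{2}$.
The second order terms containing $k$ or $\partial k$ are admissible.
Hence, as an operator on $z$,
\[
(Lv)_{1}\equiv[X_{3},X_{2}]X_{3}+(\alpha_{2}-\Gamma_{13})X_{3}^{2}
\equiv(c_{32}^{3}+\alpha_{2}-\Gamma_{13})X_{3}^{2}.
\]
This vanishes if $\alpha_{2}=\Gamma_{13}-c_{32}^{3}$. In the same way
$(Lv)_{2}\equiv0$ if $\alpha_{1}=\Gamma_{23}-c_{31}^{3}$. Finally,
$(Lv)_{3}\equiv P-\Gamma_{33}X_{3}^{2}\equiv P$ by (H3). q.e.d.

\heading{2. Linear Theory}

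All functions in this section and the next are real and are defined
on $\T$. Inner products, norms, and adjoints are those of
$L^{2}(\T,dx)$. For an operator $S$ and $\tau\in\R$ put
$S_{\tau}=e^{\tau\psi}Se^{-\tau\psi}$. For $\tau\geq1$ define the
energy norm
\[
\|z\|_{E}^{2}=\sum_{j<l}\|X_{j}X_{l}z\|^{2}
+\sum_{a}\|\widehat{\omega}^{1/2}X_{a}^{2}z\|^{2}
+\tau^{2}\|\partial z\|^{2}+\tau^{4}\|z\|^{2}.
\]
If $B$ is admissible, then
\begin{equation}\label{adm}
\|Bz\|+\|B_{\tau}z\|\leq C\|z\|_{E}
\end{equation}
with $C$ independent of $\tau$.

Hypotheses (H3) and (H4) give no information where $\zeta$ is of size
one. We compensate for this by adjoining penalty terms to the
adjoint of $\mathcal{P}$. Let
\[
Kz=\big(Tz,\,(K_{\beta}z)_{|\beta|\leq2}\big),\qquad
T=(\mathcal{P}^{*})_{\tau},\qquad
K_{\beta}=\tau^{5/2-|\beta|}\zeta\,\partial^{\beta}.
\]

\textbf{Theorem 2.1.} \textit{If $\eta$ is sufficiently small,
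depending only on $C_{1}$ and $\mu$, then there are constants $C$ and
$\tau_{0}$ such that}
\[
\tau\|z\|_{E}^{2}\leq C\|Kz\|^{2}\qquad\textit{for all }
\tau\geq\tau_{0},\ z\in C^{\infty}(\T,\R^{3}).
\]

The proof rests on the computation of a Poisson bracket. For a
covector $\xi$ write $\xi_{a}=\xi(X_{a})$ and
$\sigma_{a}=\xi_{a}+i\tau\psi_{a}$. Put
\[
p_{\tau}=(2+k_{1}k_{2}k_{3})\sigma_{1}\sigma_{2}\sigma_{3}
-\sum_{a}k_{a}\sigma_{a}^{3},\qquad
\mathfrak{b}=\frac{1}{i\tau}\{\overline{p}_{\tau},p_{\tau}\},
\]
where $\{f,f'\}=\partial_{\xi}f\cdot\partial_{x}f'
-\partial_{x}f\cdot\partial_{\xi}f'$. Then $\mathfrak{b}$ is a real
homogeneous quartic in $(\xi_{1},\xi_{2},\xi_{3},\tau)$ which is even
in $\tau$.

Call a quadratic monomial in these four variables \textit{good}
unless it is one of the $\xi_{a}^{2}$. A quartic monomial which is
even in $\tau$ is either $\xi_{a}^{2}\cdot\xi_{a}^{2}$, or
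$\xi_{a}^{2}\cdot\xi_{a}\xi_{b}$, or a product of two good monomials
having the same degree in $\tau$.\medskip

\textbf{Lemma 2.1.} \textit{Let $m_{a}=\sigma_{b}\sigma_{c}$. In
$B_{2}$ we have}
\[
\mathfrak{b}=8\mu\sum_{a}|m_{a}|^{2}+\sum_{a}\nu_{a}\xi_{a}^{4}
+\sum_{a\neq b}\nu_{ab}\xi_{a}^{3}\xi_{b}+\mathfrak{b}',
\]
\textit{where}
\[
\nu_{a}=4(\psi_{b}X_{c}+\psi_{c}X_{b})k_{a}
+O(\eta\widehat{\omega}),\qquad\nu_{ab}=O(\widehat{\omega}),
\]
\textit{and $\mathfrak{b}'$ is a combination of products of two good
monomials, with coefficients $O(\eta+\zeta^{2})$. The implied
constants depend only on $C_{1}$.}\medskip

\textit{Proof.} We have $\{\overline{\sigma}_{j},f\}=X_{j}f$ for
functions $f$ of $x$, and
\[
\{\overline{\sigma}_{j},\sigma_{l}\}=\sum_{d}c_{jl}^{d}\xi_{d}
+i\tau(X_{j}\psi_{l}+X_{l}\psi_{j}).
\]
In $B_{2}$, $c_{jl}^{d}=O(\eta)$ and
$X_{j}\psi_{l}=\mu\delta_{jl}+O(\eta)$. The terms of $\mathfrak{b}$
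which do not contain $k$ are
\[
4\sum_{j,l}(X_{j}\psi_{l}+X_{l}\psi_{j})\overline{m}_{j}m_{l}
+4\sum_{(a,b,c)}\sum_{d}c_{ab}^{d}\,\xi_{d}\,|\sigma_{c}|^{2}
(\psi_{a}\xi_{b}-\psi_{b}\xi_{a}).
\]
The first sum has degree at most two in each $\xi_{a}$. It gives
$8\mu\sum|m_{a}|^{2}$ and a contribution to $\mathfrak{b}'$. In the
second sum, the terms with $d\neq c$ also have degree at most two in
each $\xi_{a}$, and belong to $\mathfrak{b}'$. The terms with $d=c$
contain no fourth power of a $\xi_{a}$, and their coefficients are
$O(\widehat{\omega})$ by (H3).

The terms which are linear in $k$ are
\[
-\frac{4}{\tau}\,\mathrm{Im}\sum_{j,l}\overline{m}_{j}
\Big((X_{j}k_{l})\sigma_{l}^{3}
+3k_{l}\sigma_{l}^{2}\{\overline{\sigma}_{j},\sigma_{l}\}\Big).
\]
All of their coefficients are $O(\widehat{\omega})$. To find the
coefficient of $\xi_{a}^{4}$, set $\xi_{b}=\xi_{c}=0$ and let
$\tau\to0$. Then $\sigma_{b}$ and $\sigma_{c}$ are $O(\tau)$, and
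\[
\overline{m}_{a}=O(\tau^{2}),\quad
\overline{m}_{b}=-i\tau\psi_{c}\xi_{a}+O(\tau^{2}),\quad
\overline{m}_{c}=-i\tau\psi_{b}\xi_{a}+O(\tau^{2}).
\]
Only $l=a$ and $j\neq a$ contribute, and the coefficient is
$4(\psi_{b}X_{c}+\psi_{c}X_{b})k_{a}+O(\eta|k|)$.

Each remaining term contains at least two factors $k$, of which at
most one is differentiated. Its coefficients are therefore
$O(\eta\widehat{\omega})$. Since
$\widehat{\omega}\leq C_{1}\eta+\zeta^{2}$, the lemma follows.
q.e.d.\medskip

\textit{Proof of Theorem} 2.1. Let $S=(P-P^{*})/2$. By (H3) we have
$S\equiv P$, and so $\mathcal{P}^{*}\equiv-S\,I$. In view of
(\ref{adm}), it is enough to show that for scalar $z$ and large
$\tau$,
\begin{equation}\label{scalar}
\tau\|z\|_{E}^{2}\leq C\Big(\|S_{\tau}z\|^{2}
+\sum_{|\beta|\leq2}\|K_{\beta}z\|^{2}\Big).
\end{equation}

Since $S^{*}=-S$, we have $(S_{\tau})^{*}=-S_{-\tau}$, and
\[
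\|S_{\tau}z\|^{2}\geq\|S_{\tau}z\|^{2}-\|(S_{\tau})^{*}z\|^{2}
=([S_{\tau},S_{-\tau}]z,z).
\]
The commutator is odd in $\tau$, so it equals $\tau\mathcal{B}$ with
$\mathcal{B}$ a real symmetric operator which is even in $\tau$. If
$\tau$ is counted as one derivative, then $\mathcal{B}$ has order
four and principal symbol $\mathfrak{b}$.

Factor each monomial of $\mathfrak{b}$ as described before Lemma 2.1,
factoring the square of a good monomial $M$ as $M\cdot M$. This gives
$\mathfrak{b}=\sum\beta_{MM'}(x)MM'$ on $\T$. Let $M(X)$ be the
operator obtained from $M$ by replacing $\xi_{a}$ with $X_{a}$, the
indices being taken in increasing order. Let $\mathcal{B}_{0}$ be the
symmetric part of $\sum M(X)^{*}\beta_{MM'}M'(X)$. It has the same
principal symbol as $\mathcal{B}$, and is even in $\tau$. Thus
\[
\mathcal{B}-\mathcal{B}_{0}=D_{0}+\tau^{2}D_{2},
\]
where $D_{0}$ and $D_{2}$ are real symmetric operators of orders at
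most three and one. A real symmetric scalar operator has even order,
so these orders are in fact at most two and zero. The coefficients
are bounded in $C^{1}$ by (H1). Consequently
\begin{equation}\label{quad}
(\mathcal{B}z,z)\geq\int\sum\beta_{MM'}\,M(X)z\;M'(X)z\,dx
-C\tau^{-2}\|z\|_{E}^{2}.
\end{equation}

Put $\mathcal{G}^{2}=\sum_{M\text{ good}}(M(X)z)^{2}$ and
$\mathcal{Z}^{2}=\sum_{a}(X_{a}^{2}z)^{2}$. In $B_{2}$ we have
$|\psi_{a}|\geq1/2$. Hence
\[
\sum_{a}|m_{a}|^{2}=\sum_{j<l}(\xi_{j}^{2}+\tau^{2}\psi_{j}^{2})
(\xi_{l}^{2}+\tau^{2}\psi_{l}^{2})
\]
is a combination of the squares of all the good monomials, with
coefficients at least $1/8$. By Lemma 2.1 and (H4), the integrand in
(\ref{quad}) is bounded below in $B_{2}$ by
\[
(\mu-C\eta)\mathcal{G}^{2}+(4-C\eta)\omega\mathcal{Z}^{2}
-C\omega\mathcal{Z}\mathcal{G}
-C\zeta^{2}(\mathcal{G}^{2}+\mathcal{Z}^{2}),
\]
where $C$ depends only on $C_{1}$. Now $\omega\leq C_{1}\eta$. So for
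small $\eta$ the integrand is at least
\[
\tfrac{\mu}{2}(\mathcal{G}^{2}+\widehat{\omega}\mathcal{Z}^{2})
-C\zeta^{2}(\mathcal{G}^{2}+\mathcal{Z}^{2}).
\]
With a larger $C$ this lower bound also holds outside $B_{2}$, since
$\zeta=1$ there. The integral of
$\mathcal{G}^{2}+\widehat{\omega}\mathcal{Z}^{2}$ is comparable to
$\|z\|_{E}^{2}$, while
\[
\tau\int\zeta^{2}(\mathcal{G}^{2}+\mathcal{Z}^{2})\,dx\leq
C\sum_{|\beta|\leq2}\|K_{\beta}z\|^{2}.
\]
Thus (\ref{scalar}) follows from (\ref{quad}) when $\tau$ is large.
q.e.d.\medskip

We now fix $\eta$ so that Lemmas 1.1--1.3 and Theorem 2.1 hold. It is
essential that $\eta$ does not depend on the number of derivatives to
be estimated below.

\heading{3. The Moser Estimate}

We measure derivatives on the scale $\Lambda$, by means of the norms
\[
\|f\|_{N,\Lambda}^{2}=\sum_{|\alpha|\leq N}\Lambda^{-2|\alpha|}
\|\partial^{\alpha}f\|^{2}.
\]
Multiplication by a controlled function is bounded in these norms,
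uniformly in $\Lambda$. We first show that commutators with
derivatives are bounded by the energy.\medskip

\textbf{Lemma 3.1.} \textit{Let $S$ be $T$ or $T^{*}$. If
$\Lambda\geq\tau\geq1$ and $|\alpha|\leq N$, then}
\[
\Lambda^{-|\alpha|}[\partial^{\alpha},S]=\sum_{|\gamma|\leq|\alpha|}
S_{\alpha\gamma}\,\Lambda^{-|\gamma|}\partial^{\gamma},
\]
\textit{where $\|S_{\alpha\gamma}z\|+\|S_{\alpha\gamma}^{*}z\|\leq
C_{N}\|z\|_{E}$ and $C_{N}$ is independent of $\tau$.}\medskip

\textit{Proof.} The operator $S$ is a polynomial in $\tau$. The
coefficient of $\tau^{j}$ is an operator of order at most $3-j$ with
controlled coefficients, and for $j=0$ its principal part is that of
$\pm P\,I$. So $[\partial^{\alpha},S]$ is a sum of terms
$\tau^{j}f\partial^{\gamma}$, where $f$ is a derivative of order
$l\geq1$ of a controlled function, and
\[
j+l+|\gamma|\leq|\alpha|+3.
\]

Suppose first that $|\gamma|\leq|\alpha|$. Then
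$\Lambda^{|\gamma|-|\alpha|}\tau^{j}|f|\leq C\tau^{2}$. Indeed, if
$j\leq2$ we use $|f|\leq C\Lambda^{|\alpha|-|\gamma|}$. If $j=3$,
then $|\gamma|<|\alpha|$ and
$|f|\leq C\Lambda^{|\alpha|-|\gamma|-1}$, and we use
$\tau\leq\Lambda$. Such terms have the required form.

Next suppose that $|\gamma|=|\alpha|+1$. Then $j\leq1$ and $l\leq2$.
The term is an operator $\tau^{j}f\partial_{i}$ applied to a
derivative of order $|\alpha|$, with $f$ bounded in $C^{1}$. This
also has the required form.

There remain the terms with $|\gamma|=|\alpha|+2$. They arise when
exactly one derivative falls on the principal symbol of $P$. If it
falls on a factor $\xi_{a}$ of $\xi_{1}\xi_{2}\xi_{3}$, we obtain
$\xi_{b}\xi_{c}$ times a linear form in $\xi$. Otherwise we obtain a
cubic with coefficients $O(|k|+|\partial k|)$. Hence, up to terms of
the kinds already treated, these terms are admissible operators
applied to derivatives of order $|\alpha|$. Now apply (\ref{adm}) to
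these operators and their adjoints. q.e.d.\medskip

\textbf{Theorem 3.1.} \textit{For each $N$ there is a constant
$\tau_{N}$ with the following property. If $\tau=\tau_{N}$,
$\Lambda\geq\tau_{N}$, and $f\in C^{\infty}(\T,\R^{3})$, then
$K^{*}y=f$ has a solution $y\in H^{N}(\T)$ with
$\|y\|_{N,\Lambda}\leq\|f\|_{N,\Lambda}$.}\medskip

\textit{Proof.} Let $\mathcal{V}_{n}$ be the space of
$\R^{3}$-valued trigonometric polynomials of degree at most $n$. By
Theorem 2.1 there is a unique $z\in\mathcal{V}_{n}$ such that
\[
(Kz,Kz')=(f,z')\qquad\text{for all }z'\in\mathcal{V}_{n}.
\]
Let $y=Kz$, and use subscripts $\alpha$ for the derivatives
$\partial^{\alpha}$. Put $\mathcal{Y}=\|y\|_{N,\Lambda}$ and
\[
\mathcal{E}^{2}=\sum_{|\alpha|\leq N}\Lambda^{-2|\alpha|}
\|z_{\alpha}\|_{E}^{2},\qquad
\mathcal{K}^{2}=\sum_{|\alpha|\leq N}\Lambda^{-2|\alpha|}
\|Kz_{\alpha}\|^{2}.
\]
Theorem 2.1 gives $\mathcal{E}\leq C\tau^{-1/2}\mathcal{K}$.

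We claim that for $|\alpha|\leq N$ and $\Lambda\geq\tau$,
\begin{equation}\label{comm}
\begin{split}
\Lambda^{-|\alpha|}\|[\partial^{\alpha},K]z\|
&\leq C_{N}\tau^{-1/2}\mathcal{K},\\
\Lambda^{-2|\alpha|}|([\partial^{\alpha},K^{*}]y,z_{\alpha})|
&\leq C_{N}\tau^{-1/2}\mathcal{K}\mathcal{Y}.
\end{split}
\end{equation}
For the component $T$, Lemma 3.1 bounds the left-hand sides by
$C_{N}\mathcal{E}$ and $C_{N}\mathcal{E}\mathcal{Y}$. For a component
$K_{\beta}$, with $y^{\beta}=K_{\beta}z$, we have
\begin{align*}
[\partial^{\alpha},K_{\beta}]z&=\sum_{0<\gamma\leq\alpha}
\binom{\alpha}{\gamma}\frac{\partial^{\gamma}\zeta}{\zeta}\,
K_{\beta}z_{\alpha-\gamma},\\
([\partial^{\alpha},K_{\beta}^{*}]y^{\beta},z_{\alpha})
&=\sum_{0<\gamma\leq\alpha}\binom{\alpha}{\gamma}
\Big(\frac{\partial^{\gamma}\zeta}{\zeta}\,y^{\beta}_{\alpha-\gamma},
K_{\beta}z_{\alpha}\Big).
\end{align*}
By (H2) these give the bounds $C_{N}\Lambda^{-1/2}\mathcal{K}$ and
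$C_{N}\Lambda^{-1/2}\mathcal{K}\mathcal{Y}$. This proves
(\ref{comm}).

Since $Kz_{\alpha}=y_{\alpha}-[\partial^{\alpha},K]z$, it follows
that $\mathcal{K}\leq2\mathcal{Y}$ when $\tau$ is large. The choice
$z'=\partial^{2\alpha}z$ gives
$(\partial^{\alpha}K^{*}y,z_{\alpha})=(f_{\alpha},z_{\alpha})$.
Therefore
\[
\|y_{\alpha}\|^{2}=(f_{\alpha},z_{\alpha})
-([\partial^{\alpha},K^{*}]y,z_{\alpha})
+(y_{\alpha},[\partial^{\alpha},K]z).
\]
Multiply by $\Lambda^{-2|\alpha|}$, sum over $\alpha$, and use
(\ref{comm}). We obtain
\[
\mathcal{Y}^{2}\leq C_{N}\tau^{-1/2}
\big(\|f\|_{N,\Lambda}\mathcal{Y}+\mathcal{Y}^{2}\big).
\]
If $\tau=\tau_{N}$ is large enough, then
$\mathcal{Y}\leq\|f\|_{N,\Lambda}$. This bound is independent of $n$,
and a weak limit as $n\to\infty$ solves $K^{*}y=f$. q.e.d.\medskip

In terms of $L$, we have solved the linear equation up to an error
which carries a factor $\zeta$.\medskip

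\textbf{Theorem 3.2.} \textit{For each $N\geq1$ there are constants
$\tau$ and $C_{N}$ with the following property. If $\Lambda\geq\tau$
and $f\in C^{\infty}(\T,\R^{3})$, then there are functions $v$ and
$\widetilde{y}^{\beta}$, $|\beta|\leq2$, such that}
\begin{gather*}
Lv=f+e^{\tau\psi}\sum_{|\beta|\leq2}
\partial^{\beta}(\zeta\widetilde{y}^{\beta}),\\
\|v\|_{N,\Lambda}+\sum_{\beta}\|\widetilde{y}^{\beta}\|_{N,\Lambda}
\leq C_{N}\Lambda^{2}\|f\|_{N+2,\Lambda}.
\end{gather*}

\textit{Proof.} Take $\tau=\tau_{N+2}$, and solve
$K^{*}y=e^{-\tau\psi}f$ by Theorem 3.1. Write
$y=(y^{T},(y^{\beta}))$. Since
$T^{*}=e^{-\tau\psi}LQe^{\tau\psi}$, we may take
$v=Q(e^{\tau\psi}y^{T})$ and
$\widetilde{y}^{\beta}=(-1)^{|\beta|+1}\tau^{5/2-|\beta|}y^{\beta}$.
q.e.d.

\heading{4. The Nash-Moser Procedure}

We now solve $\Phi(w)=0$ in $B_{1}$ by a Newton iteration with
smoothing, using approximate inverses as in [15]. The operator
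provided by Theorem 3.2 depends on $N$. So we let $N$ increase slowly
along the iteration, and for this reason we give the details. A
function on $\T$ is said to have \textit{frequency at most} $\lambda$
if its Fourier transform is supported in $|\xi|\leq\lambda$. One step
of the iteration is described by the following proposition.\medskip

\textbf{Proposition 4.1.} \textit{For each integer $s\geq60$ there is
a constant $\lambda(s)$, independent of $\ve$, with the following
property. Let $\lambda\geq\lambda(s)$ and
$1\leq r'=r-\lambda^{-1/2}<r\leq2$. Suppose that $w=w_{0}+q$, where
$q$ has frequency at most $\lambda$, and that}
\[
|q|_{C^{20}}\leq\eta,\qquad|\Phi(w)|_{C^{3}(B_{r})}\leq\lambda^{-s}.
\]
\textit{Then there is a function $\dot{q}$ of frequency at most
$\lambda^{5/4}$ such that}
\[
\|\dot{q}\|\leq\lambda^{4-s},\qquad
|\Phi(w+\dot{q})|_{C^{3}(B_{r'})}\leq\lambda^{-5(s+1)/4}.
\]

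\textit{Proof.} Put
\[
\delta=\lambda^{-s},\qquad\Lambda=\lambda^{9/8},\qquad N=4s.
\]
Choose a cut-off function $\chi$, $0\leq\chi\leq1$, which equals $1$
on $B_{r'}$, vanishes outside $B_{r}$, and satisfies
$|\chi|_{C^{j}}\leq C_{j}\lambda^{j/2}$. The penalty is
\[
\zeta=\delta^{\chi/2}.
\]

We check the hypotheses of the linear theory. By Bernstein's
inequality, $|w|_{C^{j}(B_{3})}\leq C_{j}\lambda^{(j-20)_{+}}$. By
the chain rule, a function of the $3$-jet then has $C^{j}$ norm at
most $A_{j}\lambda^{(j-17)_{+}}$. This gives (H1). Next, if $\lambda$
is so large that $s\log\lambda\leq\lambda^{1/16}$, then
\[
|\partial^{\gamma}\zeta|\leq
C_{\gamma}(s\lambda^{1/2}\log\lambda)^{|\gamma|}\zeta\leq
C_{\gamma}\Lambda^{|\gamma|/2}\zeta,
\]
which gives (H2). Finally $|\Phi|_{3}\leq\delta\leq\zeta^{2}$ in
$B_{r}$, while outside $B_{r}$ we have $\zeta=1$ and
$|\Phi|_{3}\leq C$. So (H3) and (H4) follow from Lemma 1.3. The
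constants $C_{1}$ and $A_{j}$ are independent of $s$, $\lambda$,
$\ve$, and $q$. In the rest of the proof, $C$ may depend on $s$.

Let $F=-\chi\Phi(w)$. Then $|F|_{C^{0}}\leq C\delta$ and
$|F|_{C^{8s}}\leq C\lambda^{8s}$. By interpolation,
\[
|F|_{C^{j}}\leq C\delta^{1-j/(8s)}\lambda^{j}=C\delta\Lambda^{j},
\qquad 0\leq j\leq8s.
\]
Hence $f=(\pi_{1}F,\pi_{2}F,\pi_{3}F)$ satisfies
$\|f\|_{N+3,\Lambda}\leq C\delta$. Apply Theorem 3.2 with $N+1$ in
place of $N$, and let $\dot{w}$ be obtained from $v$ and $F$ by Lemma
1.2. Then
\begin{equation}\label{wdot}
\|\chi_{0}\dot{w}\|_{N,\Lambda}\leq C\Lambda^{3}\delta,\qquad
\|\widetilde{y}^{\beta}\|_{N,\Lambda}\leq C\Lambda^{2}\delta.
\end{equation}
Let $\dot{q}$ be the orthogonal projection of $\chi_{0}\dot{w}$ onto
the frequencies $|\xi|\leq\lambda^{5/4}$. Then
$\|\dot{q}\|\leq C\Lambda^{3}\delta\leq\lambda^{4-s}$ for large
$\lambda$.

Since $\Phi$ is quadratic in $\partial w$, in $B_{r'}$ we have
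\[
\Phi(w+\dot{q})=\big(\Phi(w)+\Phi'(w)\dot{w}\big)
+\Phi'(w)(\dot{q}-\chi_{0}\dot{w})
+\tfrac{1}{2}\Phi''(\dot{q},\dot{q}).
\]
We estimate these three terms in $C^{3}(B_{r'})$, using (\ref{wdot})
and the Sobolev embedding $H^{j+2}\subset C^{j}$.

The first term is the tensor $G$ of Lemma 1.2, whose components are
those of $Lv-f$. In $B_{r'}$ the function $\zeta$ is the constant
$\delta^{1/2}$. So this term is bounded by
\[
C\delta^{1/2}\sum_{\beta}\|\widetilde{y}^{\beta}\|_{H^{7}}\leq
C\Lambda^{9}\delta^{3/2}\leq C\lambda^{11}\delta^{3/2}.
\]
The second term is bounded by
\[
C\|\dot{q}-\chi_{0}\dot{w}\|_{H^{6}}\leq
C\lambda^{-5(N-6)/4}\Lambda^{N+3}\delta\leq
C\lambda^{11-N/8}\delta=C\lambda^{11}\delta^{3/2}.
\]
The third term is bounded by
\[
C\|\dot{q}\|_{H^{6}}^{2}\leq C\Lambda^{18}\delta^{2}\leq
C\delta^{3/2}.
\]
For large $\lambda$ the sum is at most $\lambda^{12-3s/2}$. Since
$s\geq60$, we have $12-3s/2\leq-5(s+1)/4$. q.e.d.\medskip

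\textit{Proof of Theorem} 0.3. Let $\lambda_{0}\geq\lambda(60)$ be
large, and let $r_{0}=2$, $s_{0}=60$, $q_{0}=0$. Define
\[
\lambda_{n+1}=\lambda_{n}^{5/4},\qquad
r_{n+1}=r_{n}-\lambda_{n}^{-1/2}.
\]
Put $s_{n+1}=s_{n}+1$ if $\lambda_{n+1}\geq\lambda(s_{n}+1)$, and
$s_{n+1}=s_{n}$ otherwise. Then $\lambda_{n}\geq\lambda(s_{n})$ for
all $n$, and $s_{n}\to\infty$. If $\lambda_{0}$ is large, then
$r_{n}\geq1$ for all $n$.

We construct functions $q_{n}$ of frequency at most $\lambda_{n}$
such that
\begin{equation}\label{ind}
|q_{n}|_{C^{20}}\leq\eta,\qquad
|\Phi(w_{0}+q_{n})|_{C^{3}(B_{r_{n}})}\leq\lambda_{n}^{-s_{n}}.
\end{equation}
By (\ref{start}), this holds for $n=0$ if $\ve$ is chosen small after
$\lambda_{0}$ has been fixed. Given $q_{n}$, apply Proposition 4.1
and put $q_{n+1}=q_{n}+\dot{q}_{n}$. Since $s_{n+1}\leq s_{n}+1$, the
second inequality in (\ref{ind}) holds for $n+1$. Moreover
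\begin{equation}\label{inc}
|\dot{q}_{n}|_{C^{j}}\leq C_{j}\|\dot{q}_{n}\|_{H^{j+2}}\leq
C_{j}'\lambda_{n}^{5(j+2)/4+4-s_{n}},
\end{equation}
with $C_{j}'$ depending only on $j$. For $j=20$ the right-hand side
is at most $C_{20}'\lambda_{n}^{-28}$. The sum of these numbers is
less than $\eta$ if $\lambda_{0}$ is large, so the first inequality
in (\ref{ind}) is also preserved.

As $s_{n}\to\infty$, (\ref{inc}) shows that $q_{n}$ converges in
every $C^{j}$ norm to a smooth function $q$. By (\ref{ind}),
$\Phi(w_{0}+q)=0$ in $B_{1}$. q.e.d.

\heading{5. Appendix}

Here we verify (\ref{mono}) under the hypotheses of the first two
theorems, and give examples. In this section $\nabla$ is again the
connection of $g$.\medskip

\textit{Proof of Theorem} 0.1. The planes at $p$ on which the
sectional curvature of $R_{0}$ is nonzero form a nonempty open set.
So one of them is not tangent to $\{H=0\}$. Choose a basis $V,W$ of
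this plane with $VH\neq0$. After replacing $V$ by $-V$ if necessary,
we have $(VH)R_{0}(V,W,V,W)>0$ at $p$. Extend $V,W$ to vector fields.
Now
\[
\nabla\Rm=mH^{m-1}dH\otimes R_{0}+O(|H|^{m}),
\]
and $m-1$ is even. Hence $(\nabla_{V}\Rm)(V,W,V,W)\geq cH^{m-1}$ near
$p$, with $c>0$. Since $|H|\leq Cd$, the left-hand side of
(\ref{mono}) is $O(H^{m-1})$. q.e.d.\medskip

\textit{Proof of Theorem} 0.2. By homogeneity, the right-hand side of
(\ref{mono}) is at least $c|x|^{m-1}$ near the origin. The left-hand
side is $O(|x|^{m-1})$. q.e.d.\medskip

When $m=1$, the hypothesis of Theorem 0.2 holds whenever
$\nabla\Rm(p)\neq0$. To see this, suppose that
$(\nabla_{V}\Rm)(V,W,V,W)=0$ at $p$ for all $V,W$, and let $G$ be the
Einstein tensor. Then $(\nabla_{V}G)(\theta,\theta)=0$ whenever
$V\perp\theta$. Hence $\nabla_{l}G_{ij}=g_{li}a_{j}+g_{lj}a_{i}$ for
some covector $a$. The identity $\mathrm{div}\,G=0$ gives $a=0$, and
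so $\nabla\Rm(p)=0$. Thus if $\nabla\Rm(p)\neq0$, there are $V,W$ for
which the quantity in question is nonzero. It is made positive by the
choice of the sign of $V$.

The hypothesis of Theorem 0.2 is satisfied by some metric for every
odd $m$. Indeed, let $h$ be a homogeneous polynomial with
$\partial_{1}^{2}h=-2x_{1}|x|^{m-1}$, and let
$g=dx_{1}^{2}+(1+h)dx_{2}^{2}+dx_{3}^{2}$. The leading term of
$R_{1212}$ is $x_{1}|x|^{m-1}$, whose $x_{1}$-derivative is at least
$|x|^{m-1}$. Any metric whose curvature vanishes to order $m$, with a
leading term close to that of this example, is therefore locally
embeddable, whatever its higher order terms may be.

Finally, consider the metrics
\[
g=dx_{1}^{2}+dx_{2}^{2}+dx_{3}^{2}+\phi(H)A.
\]
Here $\{H=0\}$ is a smooth surface through $p$, and $A$ is any smooth
symmetric tensor whose restriction to the tangent plane of this
surface at $p$ is nonzero. If $\phi(t)=t^{m+2}$ with $m$ odd, then
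Theorem 0.1 applies. Now let $\phi(t)=\mathrm{sgn}(t)e^{-1/t^{2}}$,
or let $\phi(t)=e^{-1/t}$ for $t>0$ and $\phi(t)=0$ for $t\leq0$. For
small $t$ we have $\phi'''\geq0$ and
$|\phi|+|\phi'|+|\phi''|\leq C|t|\phi'''$. It follows that
\[
|\Rm|\leq C|H|\phi'''(H),\qquad
\nabla\Rm=\phi'''(H)\big(dH\otimes R_{0}+O(|H|)\big),
\]
with $R_{0}(p)\neq0$. The proof of Theorem 0.1 then gives
(\ref{mono}). So these metrics, whose curvature vanishes to infinite
order at $p$, also admit smooth local isometric embeddings into
$\R^{6}$.

\heading{References}

\noindent[1] R. Bryant, P. Griffiths, D. Yang,
\textit{Characteristics and existence of isometric embeddings}, Duke
Math. J., \textbf{50} (1983), 893--994.\medskip

\noindent[2] \'E. Cartan, \textit{Sur la possibilit\'e de plonger un
espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon.
Math., \textbf{6} (1927), 1--7.\medskip

\noindent[3] G.-Q. Chen, J. Clelland, M. Slemrod, D. Wang, D. Yang,
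\textit{Isometric embedding via strongly symmetric positive systems},
Asian J. Math., \textbf{22} (2018), 1--40, arXiv:1502.04356.\medskip

\noindent[4] J. Goodman, D. Yang, \textit{Local solvability of
nonlinear partial differential equations of real principal type},
unpublished manuscript, 1988.\medskip

\noindent[5] Q. Han, \textit{Local isometric embedding of surfaces
with Gauss curvature changing sign stably across a curve}, Calc. Var.
Partial Differential Equations, \textbf{25} (2006), 79--103.\medskip

\noindent[6] L. H\"ormander, \textit{Linear Partial Differential
Operators}, Springer-Verlag, Berlin, 1963.\medskip

\noindent[7] M. Janet, \textit{Sur la possibilit\'e de plonger un
espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon.
Math., \textbf{5} (1926), 38--43.\medskip

\noindent[8] M. A. Khuri, \textit{The local isometric embedding in
$\R^{3}$ of two-dimensional Riemannian manifolds with Gaussian
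curvature changing sign to finite order on a curve}, J. Differential
Geom., \textbf{76} (2007), 249--291.\medskip

\noindent[9] J. J. Kohn, \textit{Global regularity for
$\overline{\partial}$ on weakly pseudo-convex manifolds}, Trans.
Amer. Math. Soc., \textbf{181} (1973), 273--292.\medskip

\noindent[10] Z. Long, \textit{Smooth local isometric embeddings in
dimension four}, preprint, 2026, arXiv:2611.10598.\medskip

\noindent[11] G. Nakamura, Y. Maeda, \textit{Local smooth isometric
embeddings of low-dimensional Riemannian manifolds into Euclidean
spaces}, Trans. Amer. Math. Soc., \textbf{313} (1989), 1--51.\medskip

\noindent[12] OpenAI, \textit{A smooth metric with no local isometric
immersion into three-space}, preprint, 2026,
github.com/openai/math.\medskip

\noindent[13] T. E. Poole, \textit{The local isometric embedding
problem for $3$-dimensional Riemannian manifolds with cleanly
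vanishing curvature}, Comm. Partial Differential Equations,
\textbf{35} (2010), 1802--1826.\medskip

\noindent[14] W. Yang, Y. Wang, \textit{Smooth local isometric and
conformal embeddings in optimal dimension}, preprint, 2026,
hexagon:2610.00378v4.\medskip

\noindent[15] E. Zehnder, \textit{Generalized implicit function
theorems with applications to some small divisor problems, I}, Comm.
Pure Appl. Math., \textbf{28} (1975), 91--140.

\end{document}
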